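\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\Qbar{\overline{\Q}}
\def\OL{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\q{\mathfrak{q}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\Sym{\mathrm{Sym}}
\def\Spec{\mathrm{Spec}}
\def\Ad{\mathrm{ad}}
\def\tr{\mathrm{tr}}
\def\diag{\mathrm{diag}}
\def\eps{\epsilon}
\def\rhobar{\overline{\rho}}
\def\rbar{\overline{r}}
\def\nbar{\overline{n}}
\def\Runiv{R^{\mathrm{univ}}}
\def\Rloc{R^{\mathrm{loc}}}
\def\Rps{R^{\mathrm{ps}}}

\begin{document}

\title[Counting Galois representations]{Counting two-dimensional Galois representations over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

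\begin{abstract}
Let $F$ be any number field, of degree $d$, let $p$ be a large prime which splits completely in $F$, and let $\rhobar: G_{F,S} \rightarrow \GL_2(k)$ have large image. We prove that $\rhobar$ has $O((1+h)^d)$ trianguline lifts of any given $p$-adic weight and slope at most $h$. We also bound the number of its potentially semistable lifts by the dimension of the corresponding type, with a power saving in many cases where $F$ has a complex place.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a number field of degree $d$, and let $S$ be a finite set of places containing those above a prime $p$. Let $E/\Q_p$ be a finite extension with integers $\OL$, uniformizer $\varpi$ and residue field $k$. Fix a continuous absolutely irreducible representation
$$\rhobar: G_{F,S} \rightarrow \GL_2(k).$$
By a \emph{lift} of $\rhobar$ we mean a $\Qbar_p$-point of its universal deformation ring $\Runiv$.

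Fontaine and Mazur~\cite{FM} expect finitely many potentially semistable lifts with given Hodge--Tate weights and inertial types. Allen and Calegari~\cite{AC} observed that the heuristic behind this expectation requires $\Runiv$ to be quasi-finite over the local deformation ring at $p$. They proved finiteness for totally real $F$, in any dimension, when the residual image is large. When $F$ is totally real and $\rhobar$ is totally odd, finiteness in every regular weight is due to Hu and Pa\v{s}k\=unas~\cite{HP} for $p$ split and to Emerton, Gee, Pan and Zhu~\cite{EGPZ} in general, under Taylor--Wiles hypotheses.

Reciprocity predicts more than finiteness. If $\rhobar$ is odd at the real places, its lifts should occur in the completed cohomology of $\GL_2/F$, which is an admissible representation. They should therefore satisfy the same numerical bounds as automorphic forms. Moreover, the trianguline lifts, most of which are not de Rham, should behave like overconvergent eigenforms of finite slope (see~\cite{Kis1,Hel}). For totally real $F$, one can approach such statements through modularity (see, for example,~\cite{Bel}). For a general number field, no correspondence is known in either direction. Our aim is to prove the predicted bounds for such fields as well.

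Suppose that $p$ splits completely in $F$. A lift $\rho$ is \emph{trianguline} with parameter $\delta = (\delta_{1,v},\delta_{2,v})_{v|p}$ if, for each $v|p$, there is an exact sequence of $(\varphi,\Gamma)$-modules over the Robba ring
$$0 \rightarrow \mathcal{R}(\delta_{1,v}) \rightarrow D_{\mathrm{rig}}(\rho|G_{F_v}) \rightarrow \mathcal{R}(\delta_{2,v}) \rightarrow 0,$$
where the $\delta_{i,v}$ are continuous characters of $\Q_p^{\times}$. The \emph{weight} of $\delta$ is the restriction of these characters to $\Z_p^{\times}$, and its \emph{slope} is $\sum_v v_p(\delta_{1,v}(p))$. Each term of this sum is non-negative. For an integer $a \ge 1$, the weight is \emph{$a$-analytic} if each $\delta_{1,v}/\delta_{2,v}$ is given by a convergent power series on $1 + p^a\Z_p$. Every weight is $a$-analytic for some $a$. For an inertial type $\tau$, let $\sigma(\tau)$ be the associated representation of $\GL_2(\Z_p)$ (see~\cite{Hen}).

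Let $F^+$ be the maximal totally real subfield of $F$, and put $m = [F:F^+]$. Our main result is as follows.

\begin{theorem} \label{theorem:one}
Let $F$ be any number field, and assume that:
\begin{enumerate}
\item $p$ splits completely in $F$, and $p > \max(7,m)$.
\item $\Ad^0(\rhobar)|G_{F(\zeta_p)}$ is absolutely irreducible.
\end{enumerate}
Then there is a constant $C$, depending only on $F$, $S$ and $\rhobar$, with the following properties.
\begin{enumerate}[(a)]
\item For every $a$-analytic weight and every $h \ge 0$, the number of lifts which are trianguline with a parameter of that weight and of slope at most $h$ is at most
$$C\, p^{ad} (1+h)^d.$$
\item For all integers $a_v$ and $k_v \ge 1$ and all inertial types $\tau_v$, the number of lifts which are potentially semistable at each $v|p$, with Hodge--Tate weights $\{a_v, a_v + k_v\}$ and type $\tau_v$, is at most
$$C \prod_{v|p} k_v \dim \sigma(\tau_v).$$
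\end{enumerate}
\end{theorem}

These are the orders of magnitude familiar from Hilbert modular forms. No condition is imposed on $\rhobar$ at the places above $p$ or $\infty$, and $\rhobar$ is not assumed to be modular. We record two consequences. The first says that a family of finite slope representations cannot have constant weight.

\begin{corr} \label{corr:families}
Let $\rhobar$ be as in Theorem~\ref{theorem:one}. Let $Y$ be a rigid space with a morphism to the generic fibre of $\mathrm{Spf}(\Runiv)$ having finite fibres. Suppose that there are continuous characters $\delta_{i,v}: \Q_p^{\times} \rightarrow \OL(Y)^{\times}$ such that, at each $y \in Y$, the lift $\rho_y$ is trianguline with parameter $\delta_y$. Then the weight map on $Y$ has discrete fibres.
\end{corr}

The second is a Galois-theoretic counterpart of the bounds of Marshall~\cite{Mar} and Fu~\cite{Fu} for cusp forms over fields with a complex place.

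\begin{corr} \label{corr:saving}
Let $\rhobar$ be as in Theorem~\ref{theorem:one}, and suppose in addition that:
\begin{enumerate}
\item $F$ has a complex place, or $\rhobar$ is even at some real place.
\item $p \ge 2(3^m+1)$, and the tensor induction of $\Ad^0(\rhobar)$ from $F$ to $F^+$ is absolutely irreducible on $G_{F^+(\zeta_p)}$.
\item For no $v|p$ is $(\rhobar|G_{F_v})^{\mathrm{ss}}$ a twist of $1 \oplus \overline{\eps}$, where $\eps$ is the cyclotomic character.
\end{enumerate}
Then, for fixed types $\tau_v$, the number of lifts in Theorem~\ref{theorem:one}(b) is $O\big( (\min_v k_v)^{-1} \prod_v k_v \big)$.
\end{corr}

To prove these statements, we build a substitute for completed homology out of the deformation ring. Let $\zeta$ be the Teichm\"uller lift of $\overline{\eps}^{-1}\det\rhobar$, put $\psi = \zeta\eps$, and let $R$ be the quotient of $\Runiv$ on which the determinant is $\psi$. For $v|p$, let $\Rps_v$ be the pseudodeformation ring of $\rhobar|G_{F_v}$ with determinant $\psi$. Let $P_v$ be Pa\v{s}k\=unas' projective generator of the corresponding block for $\GL_2(\Q_p)$, recalled in \S\ref{sec:local}. Put
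$$\Rloc = \widehat{\bigotimes}_{v|p} \Rps_v, \qquad M = R \,\widehat{\otimes}_{\Rloc}\, \widehat{\bigotimes}_{v|p} P_v.$$
This module has commuting actions of $R$ and $\GL_2(\Q_p)^d$. Its definition is modelled on the descriptions of completed cohomology in~\cite{Em2} and~\cite{GN}. Theorem~\ref{theorem:one} rests on the following statement.

\begin{theorem} \label{theorem:main}
Under the hypotheses of Theorem~\ref{theorem:one}, $M$ is finitely generated over $\OL[[\GL_2(\Z_p)^d]]$.
\end{theorem}

By Nakayama's lemma, this is a question about representations over $k[[u]]$. In characteristic $p$, one is free to change the Hodge--Tate weights. This device comes from~\cite{AC}, and the reduction to weight two which we use follows~\cite{HP,EGPZ}. It allows us to apply the theorems of~\cite{BLGGT} to an adjoint representation induced from $F$ to $F^+$, although such inductions are not regular in characteristic zero when $m > 1$. The passage from Theorem~\ref{theorem:main} to Theorem~\ref{theorem:one} uses the $p$-adic Langlands correspondence. The slope estimate is Wan's argument~\cite{Wan}, carried out in the setting of Emerton's Jacquet functor~\cite{Em1}.

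These results fall short of the two main conjectures discussed in~\cite{AC}: we prove neither the unramified Fontaine--Mazur conjecture nor Mazur's dimension conjecture. The restrictions to dimension two and to split primes are essential to our method.

\section{Some Local Representations} \label{sec:local}

Throughout, we enlarge $E$ when convenient. All of our constructions commute with such extensions. We normalize local class field theory so that $\eps(x) = x|x|$, and we give $\eps$ Hodge--Tate weight $1$.

Let $G = \GL_2(\Q_p)$ and $K = \GL_2(\Z_p)$. Let $K_1$ be the kernel of reduction modulo $p$ on $K$, and let $Z_1$ be its subgroup of scalars. Let $\overline{B}$ be the lower triangular Borel subgroup. For characters $\delta_1,\delta_2$ of $\Q_p^{\times}$, write $I(\delta_1,\delta_2)$ for the locally analytic induction $\Ind_{\overline{B}}^{G}(\delta_1\eps^{-1} \otimes \delta_2)$.

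Let $V$ be a two-dimensional representation of $G_{\Q_p}$ over $E$. If $V$ is absolutely irreducible, let $\Pi(V)$ be the unitary Banach representation of $G$ attached to it by Colmez~\cite{Col1}. If $V^{\mathrm{ss}} = \chi_1 \oplus \chi_2$, we \emph{define} $\Pi(V)$ to be the direct sum of the continuous inductions from $\overline{B}$ of $\chi_1\eps^{-1} \otimes \chi_2$ and of $\chi_2\eps^{-1} \otimes \chi_1$. In both cases, $\Pi(V)$ is compatible with twisting.

Fix $v|p$, write $\rbar = (\rhobar|G_{F_v})^{\mathrm{ss}}$, and drop $v$ from the notation. Let $\mathfrak{C}$ be the category Pontryagin dual to the block of $\rbar$ in the category of smooth locally admissible representations of $G$ on torsion $\OL$-modules with central character $\zeta$. Let $P$ be the direct sum of the projective envelopes of its finitely many simple objects. We use the following known facts, valid for $p \ge 5$.

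\begin{enumerate}[(A)]
\item The ring $\Rps$ is the centre of $\mathfrak{C}$, and $\mathrm{End}(P)$ is finite over it. Moreover, $P$ is projective over $\OL[[K_1/Z_1]]$. (See~\cite[\S1]{Pas} and~\cite[\S3]{EP}.)
\item Suppose that the trace of $V$ is a point $x: \Rps \rightarrow E$. Then the dual of an invariant unit ball of $\Pi(V)$ is an object of $\mathfrak{C}$ on which $\Rps$ acts through $x$. Every absolutely irreducible admissible unitary Banach representation with this property is a subquotient of $\Pi(V)$. (See~\cite[\S1, \S11]{Pas} and~\cite[\S6]{PT}.)
\item If $V$ is absolutely irreducible, then $\Pi(V)$ has non-zero locally algebraic vectors exactly when $V$ is potentially semistable with distinct Hodge--Tate weights $b < b+j$. In that case they form the representation $\pi \otimes \Sym^{j-1} \otimes \det^b$, where $\pi$ is attached to $V$ by the generic local Langlands correspondence. (See~\cite[Theorem~1.3]{CDP}.)
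\item If $V$ is absolutely irreducible and trianguline with parameter $(\delta_1,\delta_2)$, then there is a continuous $G$-equivariant map $I(\delta_1,\delta_2) \rightarrow \Pi(V)$ with finite-dimensional kernel. (See~\cite{Col2}, and also~\cite{LXZ}.)
\end{enumerate}

Let $\m$ be the maximal ideal of $\Rps$. By (A), $\Hom(P,P/\m P)$ is finite, so $P/\m P$ has finite length and is dual to an admissible representation. It follows that the coinvariants $P_{K_1}$ are finitely generated over $\Rps$. They are also $\OL$-flat, by (A).

For $x: \Rps \rightarrow E$, let $\Pi_x$ be the Banach space of continuous $\Rps$-linear maps $P \rightarrow E$. It is an admissible representation of finite length, since $P/\m P$ has finite length. As $P$ generates $\mathfrak{C}$, fact (B) gives the following.

\begin{lemma} \label{lemma:fibre}
Let $V$ have trace $x$. For every non-zero $w \in \Pi(V)$, there is a continuous $G$-equivariant map $\Pi(V) \rightarrow \Pi_x$ which does not kill $w$.
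\end{lemma}

Let $L_0 = \Q_{p^2}((-p)^{1/(p^2-1)})$. This field contains $\zeta_p$, and it trivializes every tame two-dimensional inertial type.

\begin{lemma} \label{lemma:generic}
Let $x$ be a closed point of the support of $P_{K_1}[1/p]$, and let $V$ be the semisimple representation with trace $x$. Then $V|G_{L_0}$ is crystalline with Hodge--Tate weights $\{0,1\}$.
\end{lemma}

\begin{proof}
The space $\Pi_x$ has a non-zero $K_1$-fixed vector. By (B), so does some irreducible subquotient of $\Pi(V)$.

If $V$ is irreducible, then (C) shows that it is potentially semistable of tame type with weights $\{0,1\}$. Its monodromy operator vanishes, because with these weights a non-zero monodromy operator forces $V$ to be reducible.

Otherwise $V = \chi_1 \oplus \chi_2$, and we may suppose that the subquotient belongs to the induction of $\chi_1\eps^{-1} \otimes \chi_2$. If this induction is irreducible, then both characters are trivial on $1 + p\Z_p$. If it is reducible, then they are equal and have square $\zeta$, and the same conclusion holds.
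\end{proof}

Let $A = k[[u]]$. We also allow ourselves to replace $A$ by its normalization in a finite extension of $k((u))$. Say that $r: G_{\Q_p} \rightarrow \GL_2(A)$ is \emph{of diagonal type} if, after such extensions, there exist a finite extension $L/\Q_p$, an integer $j \ge 0$, a complete Noetherian local $\OL$-flat domain $B$ with a local $\OL$-algebra map $B \rightarrow A$, and a lift of $r|G_L$ to $B$ whose $\Qbar_p$-points are
\begin{itemize}
\item crystalline with Hodge--Tate weights $\{-j,j+1\}$ at every embedding, and
\item potentially diagonalizable in the sense of~\cite[\S1.4]{BLGGT}.
\end{itemize}
The first condition is Zariski closed~\cite{Kis3}. When $j = 0$, it implies the second, by~\cite[Lemma~4.4.1]{GK}.

\begin{prop} \label{prop:local}
Let $r: G_{\Q_p} \rightarrow \GL_2(A)$ be a representation whose trace defines a map from $\Spec(A)$ to the support of $P_{K_1}$. Then $r$ is of diagonal type.
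\end{prop}

\begin{proof}
Choose an irreducible component $W$ of the support which contains the image of $\Spec(A)$. It is $\OL$-flat, and Lemma~\ref{lemma:generic} applies to all of its $\Qbar_p$-points.

Suppose first that $r \otimes k((u))$ is absolutely irreducible. Let $R^{\square}$ be the lifting ring of $r \bmod u$ with determinant $\psi$, and let $\q$ be the kernel of $R^{\square} \rightarrow A$. The ring $R^{\square}$ is a completed local ring of the scheme of representations of the universal Cayley--Hamilton algebra over $\Rps$ (see~\cite[\S3]{BIP}). Over the absolutely irreducible locus, that algebra is Azumaya~\cite[Corollary~2.23]{Che}, so this scheme is a $\mathrm{PGL}_2$-torsor there. Thus $\Rps \rightarrow R^{\square}$ is flat at $\q$. By going down, there is a prime $\q' \subset \q$ above the generic point of $W$. Put $B = R^{\square}/\q'$. The absolutely irreducible $\Qbar_p$-points of $B$ are dense, and they are crystalline over $L_0$ with weights $\{0,1\}$. This settles the first case.

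In the remaining case, we may assume that $r$ is an extension of a character $\chi_2$ by a character $\chi_1$. We claim that both have finite order on inertia. The representations in Lemma~\ref{lemma:generic} come from $p$-divisible groups over the integers of $L_0$, by~\cite{Kis2}. By Fontaine's bound~\cite{Fon}, a fixed upper ramification subgroup $G_{L_0}^{\nu}$, with $\nu > 0$, acts trivially modulo $p$ on all their lattices. For $g \in G_{L_0}^{\nu}$, the function $(\tr(g) - 2)/p$ is therefore bounded by $1$ on the generic fibre of $W$. It is thus integral over $\OL(W)$, by~\cite[Proposition~7.3.6]{dJ}, and so $\tr\, r(g) = 2$. Since $\det r(g) = 1$, we obtain $\chi_1(g) = \chi_2(g) = 1$. The image of $G_{L_0}^{\nu}$ is open in the inertia subgroup of $G_{L_0}^{\mathrm{ab}}$, which proves the claim.

Choose $L \supset L_0$ over which both characters are unramified, and lift them to unramified characters $\alpha_1,\alpha_2$ valued in $B = \OL[[u]]$. Note that $\overline{\eps}$ is trivial on $G_L$. If $\chi_1 = \chi_2$ on $G_L$, then the extension class lies in $H^1(G_L,k) \otimes A$ and dies over a finite extension. We may then take $\alpha_1\eps \oplus \alpha_2$ as our lift. If not, put $\alpha = \alpha_1/\alpha_2$. By Tate duality,
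$$H^2(G_L, B(\alpha\eps)) \simeq B/(\alpha(\mathrm{Frob}) - 1).$$
This has no $\varpi$-torsion, because $\alpha(\mathrm{Frob}) - 1$ is non-zero modulo $\varpi$. Hence $r|G_L$ lifts to an extension of $\alpha_2$ by $\alpha_1\eps$. This extension is crystalline at the dense set of points where $\alpha \neq 1$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}

We begin by stating the automorphic input. Let $\mathcal{G}_N$ be the group scheme of~\cite[\S2.1]{CHT}.

\begin{prop}[\cite{BLGGT}] \label{prop:blggt}
Let $H/H^+$ be a CM extension which is unramified at all finite places, with $\zeta_p \notin H$. Let $\Sigma$ be a finite set of places of $H^+$ which split in $H$, containing those above $p$. Let $\overline{s}: G_{H^+} \rightarrow \mathcal{G}_N(k)$ be unramified outside $\Sigma$, with $\overline{s}^{-1}(\mathcal{G}_N^0(k)) = G_H$ and with multiplier the quadratic character $\mu$ of $H/H^+$. Assume that $\overline{s}|G_{H(\zeta_p)}$ is absolutely irreducible. Assume also that $p \ge 2(e+1)$, where $e$ bounds the dimensions of the constituents of $\overline{s}$ on the subgroup generated by the Sylow pro-$p$ subgroups.

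At one place of $H$ above each place of $\Sigma$, choose a geometrically irreducible component of the generic fibre of the lifting ring. Above $p$, use instead a crystalline lifting ring of regular weight, and a component with potentially diagonalizable points. Then the ring classifying deformations with multiplier $\mu$, unramified outside $\Sigma$ and lying on the closures of these components, is finite over $\OL$.
\end{prop}

Indeed, Theorem~4.3.1 of~\cite{BLGGT} provides a lift on these components, and Theorem~4.5.1 makes it automorphic over a linearly disjoint CM extension. Theorem~2.3.2 gives finiteness over that extension, and Lemma~1.2.3 descends finiteness to $H$.

\begin{prop} \label{prop:global}
Let $R \rightarrow A$ be a local $\OL$-algebra map, with associated representation $\rho$. If $\rho|G_{F_v}$ is of diagonal type for every $v|p$, then the map has finite image.
\end{prop}

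\begin{proof}
Choose a place of $F^+$ of odd residue characteristic which splits completely in $F$ and does not lie below $S$. Choose a quadratic character $\theta$ of $G_F$ which is ramified at exactly one of the places above it. Put
$$s = \Ind_{G_F}^{G_{F^+}} \big( \Ad^0(\rho) \otimes \theta \big).$$
This representation has rank $N = 3m$, and it is orthogonal for the trace pairing.

We claim that $\overline{s}|G_{F^+(\zeta_p)}$ is absolutely irreducible. The underlying space is a sum of $m$ blocks of dimension three. An element of inertia at the chosen place acts by $-1$ on one block and by $+1$ on the others. Because $p$ splits completely in $F$, the fields $F$ and $F^+(\zeta_p)$ are linearly disjoint over $F^+$, and so $G_{F^+(\zeta_p)}$ permutes the blocks transitively. Every invariant subspace is therefore the sum of its intersections with the blocks. The claim now follows from hypothesis~(2) of Theorem~\ref{theorem:one}. Moreover, since $p > m$, every pro-$p$ subgroup preserves each block. We may thus take $e = 3$, and $p \ge 2(e+1)$ as required.

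By~\cite[Lemma~4.1.2]{CHT}, we can choose a CM extension $H/F^+$, linearly disjoint from the field cut out by $\overline{s}$ and $\zeta_p$, such that:
\begin{itemize}
\item $H/H^+$ is unramified at all finite places, and splits at the set $\Sigma$ of places lying above $p$ or above a place where $s$ ramifies;
\item every completion of $H$ above $p$ contains $\zeta_p$, trivializes $\theta|G_{F_v}$ for all $v|p$, and contains the fields $L$ supplied by the definition of diagonal type.
\end{itemize}
In particular, $\zeta_p \notin H$. If $c \in G_{H^+}$ is a complex conjugation, then the pairing $\langle x, s(c)y \rangle$ is symmetric. By~\cite[Lemma~2.1.1]{CHT}, it extends $s|G_H$ to a homomorphism $G_{H^+} \rightarrow \mathcal{G}_N(A)$ with multiplier $\mu$.

It remains to find local components whose closures contain $s$. Away from $p$, they exist because the lifting rings are $\OL$-flat~\cite[Theorem~2.5]{Sho}. At a place $w|p$ of $H$, we have $s|G_{H_w} = \bigoplus_{i=1}^{m} \Ad^0(r_i)$, where each $r_i$ is a restriction of some $\rho|G_{F_v}$. Let $\widetilde{r}_i$ over $B_i$ be the lifts given by hypothesis. Let $B$ be the quotient of $\widehat{\bigotimes}_i B_i$ by a minimal prime contained in the kernel of the map to $A$. It is an $\OL$-flat domain. Since $\overline{\eps}$ is trivial on $G_{H_w}$, the representation
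$$\bigoplus_{i=1}^{m} \Ad^0(\widetilde{r}_i) \otimes \eps^{b_i}$$
over $B$ lifts $s|G_{H_w}$ for any integers $b_i$. Its $\Qbar_p$-points are crystalline and potentially diagonalizable. If the $b_i$ are far enough apart, then its Hodge--Tate weights are distinct. Any component containing the image of $\Spec(B[1/p])$ is therefore suitable.

By Proposition~\ref{prop:blggt}, $s|G_H$ is conjugate to a representation over a finite subring of $A$. So $\Ad^0(\rho)$ has finite image. As $\det\rho$ has finite image, so does $\rho$. The traces of $\rho$ are then algebraic over $k$, and hence lie in $k$. Since $R$ is topologically generated by traces, the result follows.
\end{proof}

We can now prove Theorem~\ref{theorem:main}. By the topological form of Nakayama's lemma, it is enough to show that
$$M_{K_1^d}/\varpi = (R/\varpi) \otimes_{\Rloc} \widehat{\bigotimes}_{v|p} (P_v)_{K_1}$$
is finite. It is a finitely generated $R$-module. If it were infinite, its support would contain a prime $\q \ni \varpi$ with $\dim R/\q = 1$. The normalization of $R/\q$ is a ring of the form $A$. For each $v|p$, the resulting map $\Spec(A) \rightarrow \Spec(\Rps_v)$ lands in the support of $(P_v)_{K_1}$. Propositions~\ref{prop:local} and~\ref{prop:global} then show that $R/\q$ is finite, which is a contradiction. \qed

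\section{Some Counting Arguments}

Let $\Pi$ be the space of continuous $\OL$-linear maps $M \rightarrow E$, with the supremum norm. The group $G^d$ acts on it by isometries, commuting with $R$. For $x,y \in \Q_p^d$, define elements of $G^d$ by
$$n(x) = \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix}, \qquad \nbar(y) = \begin{pmatrix} 1 & 0 \\ y & 1 \end{pmatrix}, \qquad t = \begin{pmatrix} p & 0 \\ 0 & 1 \end{pmatrix}.$$
Here and below, operations on $\Q_p^d$ are componentwise. Let $N_0 = n(\Z_p^d)$, let $T_0$ be the diagonal subgroup of $K^d$, and let $I = \nbar(p\Z_p^d)\,T_0 N_0$ be the Iwahori subgroup. By Theorem~\ref{theorem:main}, $M$ has finitely many generators $\ell_1,\ldots,\ell_r$ over $\OL[[I]]$. Regarding them as functionals on $\Pi$, we have
\begin{equation} \label{eq:norm}
\|w\| = \max_{i} \, \sup_{g \in I} |\ell_i(gw)|.
\end{equation}
The same generators serve after any extension of $E$. When bounding the size of a finite set of lifts, we may therefore assume that they are all defined over $E$.

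Let $x: R \rightarrow E$ be a point, with local representations $V_v$ of traces $x_v$. Multiplying functionals embeds $\bigotimes_v \Pi_{x_v}$ in the eigenspace $\Pi[x]$ on which $R$ acts through $x$. Together with Lemma~\ref{lemma:fibre}, this gives:

\begin{lemma} \label{lemma:eigen}
Given non-zero vectors $w_v \in \Pi(V_v)$, there is a bounded $G^d$-equivariant multilinear map $\prod_v \Pi(V_v) \rightarrow \Pi[x]$ which does not vanish at $(w_v)_v$.
\end{lemma}

Eigenspaces for distinct points are linearly independent. So we can count points of $R$ by counting vectors in $\Pi$.

\subsection{Proof of Theorem~\ref{theorem:one}}

As $p$ is odd, each lift is uniquely of the form $\rho_0 \otimes \eta$, where $\rho_0$ is a point of $R$ and $\eta$ is a character of $G_{F,S}$ with trivial reduction. In both parts of the theorem, the determinant is prescribed on inertia above $p$, and hence so is $\eta$. By class field theory, the number of possible $\eta$ is bounded in terms of $F$, $S$ and $p$. We may therefore fix $\eta$ and count the $\rho_0$.

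We start with (b). Let $\sigma$ be the representation
$$\bigotimes_{v|p} \Big( \sigma(\tau_v) \otimes \Sym^{k_v - 1} \otimes {\det}^{a_v} \otimes (\eta_v^{-1} \circ \det) \Big)$$
of $K^d$. If $\rho_0$ is one of the points being counted, then $\Pi(V_v)$ contains the $v$-th factor of $\sigma$. For irreducible $V_v$ this is (C), and for reducible $V_v$ one uses the locally algebraic functions in the appropriate principal series. By Lemma~\ref{lemma:eigen}, the number of points is at most $\dim \Hom_{K^d}(\sigma,\Pi)$. By~\eqref{eq:norm}, such a homomorphism is determined by its composites with $\ell_1,\ldots,\ell_r$. This dimension is therefore at most $r \dim\sigma$, which proves (b).

For (a), consider the operator
$$U = \sum_{x \in \{0,\ldots,p-1\}^d} n(x)\,t$$
on $\Pi^{N_0}$.

\begin{lemma} \label{lemma:slopes}
Let $\chi$ be a continuous character of $T_0$ such that $\kappa(z) = \chi(\diag(z,z^{-1}))$ is given by a convergent power series on $1 + p^a\Z_p^d$. Let $W \subset \Pi^{N_0}$ be the span of finitely many locally analytic vectors on which $T_0$ acts by $\chi$, each of which is an eigenvector of $U$ with eigenvalue of valuation at most $h$. Then
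$$\dim W \le 2r\,p^{ad}(2h+1)^d.$$
\end{lemma}

\begin{proof}
For $b \ge a$, let $\|f\|_b$ denote the Gauss norm of a power series $f(y)$ on the closed polydisc of radius $p^{-b}$. Call $w$ \emph{$b$-analytic} if $y \mapsto \nbar(y)w$ is given by a convergent power series on $p^b\Z_p^d$, and write $\|w\|_b$ for the Gauss norm of this series. For $x \in \Z_p^d$, the substitution $y \mapsto y/(1+xy)$ is an automorphism of the polydisc. The series $\kappa(1+xy)$ is a unit with constant term $1$, so multiplication by it preserves Gauss norms. We shall twice use the identity
\begin{equation} \label{eq:matrix}
n(x)\,\nbar(y) = \nbar\Big(\frac{y}{1+xy}\Big)\, \diag\big(1+xy,(1+xy)^{-1}\big)\, n\Big(\frac{x}{1+xy}\Big).
\end{equation}

Let $w \in W$. The vector $tw$ is fixed by $n(p\Z_p^d)$. Applying~\eqref{eq:matrix} to $n(-x)\nbar(y)n(x)$, we find that
$$\nbar(y)\,Uw = \sum_x \kappa(1-xy)\, n(x)\,t\; \nbar\Big(\frac{py}{1-xy}\Big)\,w \qquad (y \in p\Z_p^d).$$
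So if $b \ge a$ and $w$ is $(b+1)$-analytic, then $Uw$ is $b$-analytic and $\|Uw\|_b \le \|w\|_{b+1}$. As $U$ is invertible on $W$, descending induction shows that every element of $W$ is $a$-analytic. Let $W_a \subset W_{a+1}$ be the unit balls of $W$ for the two norms. We have shown that $UW_{a+1} \subset W_a$. Normalizing lengths so that $\OL/p$ has length one, we obtain
\begin{equation} \label{eq:length}
\mathrm{length}(W_{a+1}/W_a) \le v_p(\det U|W) \le h \dim W.
\end{equation}

We now bound this length from below. Put $f_{i,w}(y) = \ell_i(\nbar(y)w)$. Write $g \in I$ as $\nbar(y_0)\,s\,n(x)$ with $s \in T_0$. By~\eqref{eq:matrix},
$$\ell_i(g\,\nbar(y)w) = \chi(s)\,\kappa(1+xy)\, f_{i,w}\Big(y_0 + \frac{cy}{1+xy}\Big)$$
for some $c \in (\Z_p^{\times})^d$ depending only on $s$. It follows from~\eqref{eq:norm} that
$$\|w\|_b = \max_i \max_{y_0 \in p\Z_p^d} \|f_{i,w}(y_0 + \,\cdot\,)\|_b \qquad (b \ge a).$$
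Taking $b = a$ embeds $W$ isometrically in a sum of $r\,p^{(a-1)d}$ Tate algebras in the variables $z = (y - y_0)/p^a$. Each of these has the orthonormal basis
$$\prod_{v|p} z_v^{i_v} (z_v^p - z_v)^{j_v}, \qquad 0 \le i_v < p, \quad j_v \ge 0.$$
On a polydisc of radius $p^{-1}$ centred at a point of $\Z_p^d$, such a basis element has norm at most $p^{-\sum j_v}$.

Let $J \ge 1$ be an integer, and let $W' \subset W$ be the subspace on which all coordinates with $\sum j_v < J$ vanish. It has codimension at most $r\,p^{ad}J^d$, and $p^{-J}(W_a \cap W') \subset W_{a+1}$. Comparing with~\eqref{eq:length} gives
$$J\,(\dim W - r\,p^{ad}J^d) \le h \dim W.$$
Now take $J = \lfloor 2h \rfloor + 1$.
\end{proof}

Let $\rho_0$ be one of the points being counted in (a), with parameter $\delta$. Twisting by $\eta^{-1}$ has changed neither the slope nor the ratios $\delta_{1,v}/\delta_{2,v}$.

We first adjust $\delta$ at the places where $V_v$ is reducible. Say that $V_v$ has sub-character $\chi_1$ and quotient $\chi_2$. Then either $\delta_v = (\chi_1,\chi_2)$, or $\mathcal{R}(\delta_{1,v})$ maps non-trivially to $\mathcal{R}(\chi_2)$. In the second case, $\delta_v = (x^j\chi_2, x^{-j}\chi_1)$ for some $j \ge 0$, where $x$ is the identity character, and we replace $\delta_v$ by $(\chi_2,\chi_1)$. If $j > 0$, then comparing Sen weights shows that $j$ is the weight of $\delta_{1,v}/\delta_{2,v}$. So, after these replacements, there are at most $2^d$ possible weights. All of them are $a$-analytic, and the slope has not increased. We may fix one of them.

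For every $v|p$, there is now a continuous equivariant map $I(\delta_{1,v},\delta_{2,v}) \rightarrow \Pi(V_v)$ with finite-dimensional kernel. This is (D) if $V_v$ is irreducible, and it is clear otherwise. Let $f_v \in I(\delta_{1,v},\delta_{2,v})$ be the function supported on $\overline{B}\,n(\Z_p)$ with value $1$ on $n(\Z_p)$. Its translates by $n(\Q_p)$ span an infinite-dimensional space, so its image in $\Pi(V_v)$ is non-zero. It is fixed by $n(\Z_p)$, the diagonal subgroup of $K$ acts on it by $\delta_{1,v}\eps^{-1} \otimes \delta_{2,v}$, and
$$\sum_{x=0}^{p-1} n(x)\,\diag(p,1)\,f_v = \delta_{1,v}(p)\,f_v.$$
Lemma~\ref{lemma:eigen} now produces a non-zero locally analytic vector in $\Pi^{N_0}$ which lies in the eigenspace of $\rho_0$. The group $T_0$ acts on it by a character depending only on the weight, and $U$ acts by $\prod_v \delta_{1,v}(p)$. Lemma~\ref{lemma:slopes} completes the proof of (a). \qed

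\subsection{Proof of Corollary~\ref{corr:families}}

On an affinoid open subset of $Y$, each $\delta_{1,v}(p)$ is a unit, so the slope is bounded. By Theorem~\ref{theorem:one}(a), such an open subset has only finitely many points of any given weight. \qed

\subsection{Proof of Corollary~\ref{corr:saving}}

We first show that $\dim R \le 2d$, using the sign of complex conjugation as in~\cite{Cal}. Number the places above $p$, and define $j_v$ by $2j_v + 1 = 3^i$ at the $i$-th place.

Each $\rhobar|G_{F_v}$ has a potentially crystalline, potentially diagonalizable lift with determinant $\psi$ and Hodge--Tate weights $\{-j_v, j_v+1\}$. If it is irreducible, take a suitable twist of the induction of a character of $G_{\Q_{p^2}}$. If it is reducible, take an ordinary lift; the extension class lifts by hypothesis~(3). The same hypothesis shows that the lifting ring with determinant $\psi$ is formally smooth of relative dimension six. The component of the potentially crystalline lifting ring through our lift has relative dimension four~\cite{Kis3}. Let $R'$ be the quotient of $R$ obtained by imposing these $d$ components. Serre's inequality for intersections in a regular local ring gives $\dim R' \ge \dim R - 2d$. By Proposition~\ref{prop:global}, $R'/\varpi$ has no one-dimensional quotient, so $R'$ is finite over $\OL$.

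If $\dim R > 2d$, it follows that $R'$ has a $\Qbar_p$-point $\rho$. Let $s$ be the tensor induction of $\Ad^0(\rho)$ to $F^+$. It is orthogonal of dimension $3^m$ and potentially diagonalizable. Its Hodge--Tate weights are distinct, by the uniqueness of balanced ternary expansions. By hypothesis~(2) and~\cite[Theorem~C]{BLGGT}, it becomes automorphic over a totally real extension, which may be chosen so that $s$ remains irreducible. Taylor's theorem for odd-dimensional self-dual representations~\cite{Tay} then gives $\tr\, s(c) = \pm 1$ for every complex conjugation $c$. On the other hand, $\tr\, s(c)$ is a product over the places of $F$ above the real place of $c$. An odd real place contributes $-1$, while an even real place or a complex place contributes $3$. This contradicts hypothesis~(1).

Let $\Lambda = \OL[[(K_1/Z_1)^d]]$, which has dimension $1 + 3d$. Irreducible smooth mod $p$ representations of $G$ have Gelfand--Kirillov dimension at most one~\cite{Mor}. Hence $M/\m_R M$ has dimension at most $d$ over $\Lambda$. Passing to the quotient by one element of $\m_R$ lowers the dimension by at most one (see~\cite[Appendix~A]{GN}). Using a system of parameters of $R$, we obtain
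$$\dim_{\Lambda} M \le \dim R + d \le 3d.$$
Thus $M$ is a torsion $\Lambda$-module.

Let $\Gamma \subset \SL_2(\Z_p)^d$ be a principal congruence subgroup acting trivially on $\bigotimes_v \sigma(\tau_v)$. As in the proof of Theorem~\ref{theorem:one}(b), the number of lifts is bounded by a constant multiple of
$$\dim \Hom_{\Gamma}\Big(M, \bigotimes_{v|p} \Sym^{k_v - 1}\Big).$$
Fu~\cite[\S1]{Fu} proves that, for every finitely generated torsion module over the Iwasawa algebra of $\Gamma$, this dimension is $O\big((\min_v k_v)^{-1} \prod_v k_v\big)$. \qed

\begin{thebibliography}{BLGGT}

\bibitem[AC]{AC} P.~Allen and F.~Calegari, \emph{Finiteness of unramified deformation rings}, Algebra Number Theory \textbf{8} (2014).

\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem[Bel]{Bel} R.~Bellovin, \emph{Modularity of trianguline Galois representations}, arXiv:2108.02823.

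\bibitem[BIP]{BIP} G.~B\"ockle, A.~Iyengar and V.~Pa\v{s}k\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi \textbf{11} (2023).

\bibitem[Cal]{Cal} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture}, Invent. Math. \textbf{185} (2011).

\bibitem[Che]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. \textbf{414} (2014).

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem[Co1]{Col1} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem[Co2]{Col2} P.~Colmez, \emph{La s\'erie principale unitaire de $\GL_2(\Q_p)$: vecteurs localement analytiques}, London Math. Soc. Lecture Note Ser. \textbf{414} (2014).

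\bibitem[CDP]{CDP} P.~Colmez, G.~Dospinescu and V.~Pa\v{s}k\=unas, \emph{The $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$}, Camb. J. Math. \textbf{2} (2014).

\bibitem[dJ]{dJ} A.~J. de~Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995).

\bibitem[Em1]{Em1} M.~Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006).

\bibitem[Em2]{Em2} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_2/\Q$}, preprint (2011).

\bibitem[EGPZ]{EGPZ} M.~Emerton, T.~Gee, L.~Pan and X.~Zhu, \emph{Prescribed lifts of 2-dimensional representations}, arXiv:2606.25485.

\bibitem[EP]{EP} M.~Emerton and V.~Pa\v{s}k\=unas, \emph{On the effaceability of certain $\delta$-functors}, Ast\'erisque \textbf{331} (2010).

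\bibitem[Fon]{Fon} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985).

\bibitem[FM]{FM} J.-M. Fontaine and B.~Mazur, \emph{Geometric Galois representations}, in Elliptic curves, modular forms, and Fermat's last theorem, International Press (1995).

\bibitem[Fu]{Fu} W.~Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. \textbf{200} (2024).

\bibitem[GK]{GK} T.~Gee and M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi \textbf{2} (2014).

\bibitem[GN]{GN} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[Hel]{Hel} E.~Hellmann, \emph{Families of trianguline representations and finite slope spaces}, arXiv:1202.4408.

\bibitem[Hen]{Hen} G.~Henniart, \emph{Sur l'unicit\'e des types pour $\GL_2$}, appendix to an article of C.~Breuil and A.~M\'ezard, Duke Math. J. \textbf{115} (2002).

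\bibitem[HP]{HP} Y.~Hu and V.~Pa\v{s}k\=unas, \emph{On crystabelline deformation rings of $\mathrm{Gal}(\Qbar_p/\Q_p)$}, Math. Ann. \textbf{373} (2019).

\bibitem[Ki1]{Kis1} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. \textbf{153} (2003).

\bibitem[Ki2]{Kis2} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. \textbf{253} (2006).

\bibitem[Ki3]{Kis3} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[LXZ]{LXZ} R.~Liu, B.~Xie and Y.~Zhang, \emph{Locally analytic vectors of unitary principal series of $\GL_2(\Q_p)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[Mar]{Mar} S.~Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. \textbf{175} (2012).

\bibitem[Mor]{Mor} S.~Morra, \emph{Invariant elements for $p$-modular representations of $\GL_2(\Q_p)$}, Trans. Amer. Math. Soc. \textbf{365} (2013).

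\bibitem[Pa]{Pas} V.~Pa\v{s}k\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES \textbf{118} (2013).

\bibitem[PT]{PT} V.~Pa\v{s}k\=unas and S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Sho]{Sho} J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l \neq p$}, Duke Math. J. \textbf{167} (2018).

\bibitem[Tay]{Tay} R.~Taylor, \emph{The image of complex conjugation in $l$-adic representations associated to automorphic forms}, Algebra Number Theory \textbf{6} (2012).

\bibitem[Wan]{Wan} D.~Wan, \emph{Dimension variation of classical and $p$-adic spaces of modular forms}, Invent. Math. \textbf{133} (1998).

\end{thebibliography}

\end{document}
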